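\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\title[ ]{Smoothness of Zagier's figure-eight function at almost every point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Let $J$ be the Kashaev invariant of the figure-eight knot. We prove that Zagier's function $h(r)=\ln (J(r)/J(1/r))$ has a Taylor expansion to all orders at almost every real number, and we determine exactly at which irrationals it does. We also prove Zagier's conjecture that $h$ is smooth from each side at every nonzero rational.
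\end{abstract}
\maketitle

\section{Introduction}

Set
\begin{equation*}
w(x)=4\sin^2\pi x,\qquad P_n(x)=\prod_{j=1}^n w(jx),\qquad P_0(x)=1.
\end{equation*}
The Kashaev invariant of the figure-eight knot at a reduced fraction $r=p/q$ is
\begin{equation*}
J(r)=\sum_{n=0}^{q-1}P_n(r).
\end{equation*}
It is even and $1$-periodic. To describe its behavior under the other generator of the modular group, Zagier \cite{Za} introduced
\begin{equation*}
h(r)=\ln\frac{J(r)}{J(1/r)},\qquad r\in\Q\setminus\{0\}.
\end{equation*}
Since $h(-r)=h(r)$, we only consider $r>0$. We write $v=\int_0^{5/6}\ln w(x)\,dx$, so that $2\pi v$ is the hyperbolic volume of the knot complement.

Numerical experiments led Zagier to the following picture (see also the introductions of \cite{BD,AB2}).

{\bf Zagier's predictions:} At every nonzero rational, $h$ has a jump and is $C^\infty$ from the left and from the right. At irrationals, $h$ is continuous but in general not differentiable.

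The following results are known.
\begin{itemize}
\item $J(1/n)\sim 3^{-1/4}n^{3/2}e^{vn}$ as $n\to\infty$ \cite{AH}.
\item For $\gamma\in \mathrm{SL}_2(\Z)$, the quotient $J(\gamma X)/J(X)$ has a full asymptotic expansion as $X\to\infty$ through rationals \emph{with bounded denominators} \cite{BD,GZ}. This describes $h$ near a rational point, but only along sparse sequences.
\item $J$ is an entry of a matrix-valued function whose modular cocycle is studied in \cite{GZ} and is related to state integrals \cite{GK,GGMW}.
\end{itemize}
For unrestricted rationals, the strongest published result that we know is due to Aistleitner and Borda \cite{AB2}.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] If the partial quotients of an irrational $\alpha$ are unbounded, then $h(r)$ has a finite limit as $r\to\alpha$.
\item[(b)] $h(r)=v/r+O(1+|\ln r|)$ for all rational $r\in(0,1]$.
\end{itemize}
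\end{theorem}

They conjecture that $h(r)-v/r+\frac32\ln r$ is bounded on $(0,1)$. They also leave open whether the one-sided limits at rationals exist, how large the jumps are, and whether every jump goes downward. We answer these questions and study differentiability at irrationals.

We say that $h$ is \emph{$M$ times differentiable} at $\alpha$ if there is a polynomial $T$ such that
\begin{equation*}
h(r)=T(r)+o(|r-\alpha|^M)\quad\text{as } r\to\alpha,\ r\in\Q.
\end{equation*}
We say that $h$ is \emph{smooth} at $\alpha$ if this holds for every $M$. For an irrational $\alpha=[a_0;a_1,a_2,\dots]$ with convergents $p_k/q_k$, let
\begin{equation*}
\sigma(\alpha)=\liminf_{k\to\infty}\frac{a_1+\cdots+a_k}{\ln q_{k+1}}.
\end{equation*}

The main theorem is the following.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ such that for every irrational $\alpha>0$ and every integer $M\geq1$,
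\begin{itemize}
\item[(a)] if $\sigma(\alpha)>C_0M$, then $h$ is $M$ times differentiable at $\alpha$;
\item[(b)] if $\sigma(\alpha)<M/C_0$, then $h$ is not $M$ times differentiable at $\alpha$.
\end{itemize}
In particular, $h$ is smooth at $\alpha$ if and only if $\sigma(\alpha)=\infty$.
\end{theorem}

For almost every $\alpha$, $(a_1+\cdots+a_k)/k\to\infty$, while $(\ln q_k)/k$ has a finite limit (e.g., \cite{RS}). Thus we obtain

\begin{theorem}\label{almost}
The function $h$ is smooth at Lebesgue almost every point.
\end{theorem}

\begin{remark}
The predicted non-differentiability is therefore false in the sense of measure. It is true in the sense of category, because $\sigma=0$ on a residual set. At a badly approximable number $h$ is never smooth, although it is differentiable at $[0;a,a,\dots]$ for all large $a$. We have not optimized $C_0$, and we do not decide differentiability at the golden mean. Continuity at points with small $\sigma$ is not addressed here.
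\end{remark}

The proof of part (b) relies on the next theorem, which confirms the prediction at rationals. The function $B$ in it is smooth and positive on $(0,\infty)$, and is defined in \eqref{ABD}.

\begin{theorem}\label{rational}
Let $r_0=p/q>0$ be a reduced fraction. There are real numbers $h_j^\pm$ such that for every $M$,
\begin{equation*}
h(r)=\sum_{j=0}^M h_j^{\pm}(r-r_0)^j+O(|r-r_0|^{M+1})\quad\text{as } r\to r_0^\pm,\ r\in\Q.
\end{equation*}
Moreover $h_0^->h_0^+$. More precisely,
\begin{equation}\label{jump}
e^{-h_0^+}-e^{-h_0^-}=\frac{\sqrt3\,q\,B(r_0)}{w(\frac1{6q})Z_+Z_-},\qquad
Z_\pm=\sum_{n=0}^{q-1}\prod_{j=1}^n w\Big(jr_0\mp\frac1{6q}\Big).
\end{equation}
\end{theorem}

At the origin we prove a strong form of the conjecture of Aistleitner and Borda.

\begin{theorem}\label{zero}
There are real numbers $c_j$ such that for every $M$,
\begin{equation*}
h(r)=\frac vr-\frac32\ln r-\frac{\ln3}4+\sum_{j=1}^Mc_jr^j+O(r^{M+1})\quad\text{as } r\to0^+,\ r\in\Q.
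\end{equation*}
\end{theorem}

Together, these two theorems remove the restriction on denominators from the modularity relation.

\begin{theorem}\label{modular}
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$ with $c>0$. There are real numbers $D_j$, with $D_0>0$, such that for every $M$,
\begin{equation*}
\frac{J(\gamma X)}{J(X)}=X^{3/2}e^{vX}\Big(\sum_{j=0}^MD_jX^{-j}+O(X^{-M-1})\Big)
\end{equation*}
as $X\to+\infty$ through all rationals. The implied constant depends only on $\gamma$ and $M$.
\end{theorem}
\begin{proof}
We use induction on $c$. By periodicity we may assume $0\le a<c$. If $a=0$, then $\gamma X=-1/(X+d)$, the quotient equals $e^{h(1/(X+d))}$, and Theorem \ref{zero} applies. If $a>0$, then $J(\gamma X)=e^{h(\gamma X)}J(\gamma'X)$ with $\gamma'=\left(\begin{smallmatrix}-c&-d\\a&b\end{smallmatrix}\right)$. Since $\gamma X=\frac ac-\frac1{c(cX+d)}$, Theorem \ref{rational} expands $h(\gamma X)$ in powers of $1/X$. The induction hypothesis applies to $\gamma'$.
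\end{proof}

\section{The framework of the proofs}

Let $r=p/q$ be reduced. We have the classical identities
\begin{equation}\label{mult}
\prod_{j=0}^{q-1}w(x+jr)=w(qx),\qquad P_{q-1}(r)=q^2.
\end{equation}
Define a $1$-periodic function $b_r$ on $\frac1q\Z$ by $b_r(nr)=P_{n-1}(r)$ for $1\le n\le q$. Then
\begin{equation}\label{brec}
b_r(x+r)=w(x)b_r(x)+\mathbf 1_{\Z}(x).
\end{equation}
Because $w$ is even, \eqref{mult} gives $P_{n-1}(r)P_{q-n}(r)=q^2$, which is the reflection principle of \cite{AB1}. Equivalently,
\begin{equation}\label{refl}
b_r(x)b_r(r-x)=q^2.
\end{equation}
Let $\nu_r$ be the probability measure on $\R/\Z$ with mass $b_r(x)/J(r)$ at each $x\in\frac1q\Z/\Z$. Let $\LL_rg(x)=w(x)g(x+r)$. By \eqref{brec}, for every function $g$ and every set $E$ on $\R/\Z$,
\begin{equation}\label{conf}
\int(\LL_rg-g)\,d\nu_r=-\frac{g(r)}{J(r)},
\end{equation}
and
\begin{equation}\label{mass}
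\int_E\prod_{j=0}^{n-1}w(y+jr)\,d\nu_r(y)\le\nu_r(E+nr)\le1.
\end{equation}

Define the trigonometric polynomials
\begin{equation*}
J_N(z)=\sum_{n=1}^NP_{n-1}(z),\qquad U_N(z)=\sum_{n=1}^NP_{n-1}(z)\sin2\pi nz,
\end{equation*}
and the function
\begin{equation*}
t(r)=\int\sin2\pi x\,d\nu_r(x)=\frac{U_q(r)}{J_q(r)}\in[-1,1].
\end{equation*}
The irregular behavior of $h$ is carried by $t$ and $1/J$.

\begin{theorem}\label{reduce}
There are real functions $A,B,D\in C^\infty(0,\infty)$, with $B>0$, such that for all rational $r>0$,
\begin{equation}\label{red}
e^{-h(r)}=A(r)-B(r)t(r)-\frac{D(r)}{J(r)}.
\end{equation}
In particular, $h$ is locally bounded on $(0,\infty)$.
\end{theorem}

Identities of the type \eqref{red} belong to the theory of state integrals \cite{GK,GGMW,GZ}, and $B$ is, up to normalization, the Andersen--Kashaev integral of the figure-eight knot \cite{AK}. We include a direct proof, since we need this exact form together with the sign of $B$.

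Two elementary identities will be used repeatedly. The first is
\begin{equation}\label{trig}
2(\sin2\pi y-\sin2\pi x)=\cot\pi(x+y)\,\big(w(y)-w(x)\big),\qquad x+y\notin\Z.
\end{equation}
For the second, let $K$ be any function and put $\Phi(y)=\sum_{n=0}^{N-1}P_n(r)K(y+nr)$. Since $P_{n-1}(r)w(nr)=P_n(r)$,
\begin{multline}\label{tele}
\sum_{n=1}^NP_{n-1}(r)K(y+nr)\big(w(y)-w(nr)\big)\\
=\LL_r\Phi(y)-\Phi(y)+K(y)-P_N(r)K(y+Nr).
\end{multline}

To prove Theorem \ref{main}(a), we approximate $t$ near $\alpha$ by the analytic functions $U_{q_k}/J_{q_k}$. By \eqref{trig} and \eqref{tele} with $K(y)=\cot\pi y$, the function $J_N\sin2\pi y-U_N$ is of the form $\LL_rg-g$ up to two boundary terms, so \eqref{conf} suggests that its integral is small compared with $J_N$. The obstruction is the mass of $\nu_r$ near the poles $y=-nr$ of $\Phi$.

We remove this obstruction with the idea of Liu's proof of the HRT conjecture for almost every $(1,3)$ configuration \cite{Liu}, which builds on \cite{Dem} (see also \cite{DZ}). There, a product along a forward orbit is matched with a product along a backward orbit, so that a solution of $f(x+1)=P(x)f(x)$ cannot be small at both ends. The matching survives a polynomially small displacement of the orbit, because the loss is controlled by a sum of reciprocals of size $q\ln q$. In our setting the forward product $P_n(r)$ is matched with the product along an orbit that starts near $-nr$ and ends near $0$. By \eqref{mass}, the mass of $\nu_r$ near $-nr$ is then $O(1/P_n(r))$. This compensates for the residue of $\Phi$ at that pole.

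In \S3 we collect the product estimates and prove Theorem \ref{reduce}. Theorems \ref{zero} and \ref{rational} are proved in \S4, and Theorem \ref{main} in \S5.

\section{Preliminaries}

We write $\|x\|$ for the distance from $x$ to $\Z$. The letters $C$ and $c$ stand for positive constants, which are absolute unless we say otherwise. We use the standard facts
\begin{equation}\label{cf}
\Big|\alpha-\frac{p_k}{q_k}\Big|\le\frac1{q_kq_{k+1}},\qquad \|n\alpha\|\ge\frac1{2q_k}\quad(1\le n<q_k),\qquad q_{k+2}\geq 2q_k.
\end{equation}
The next two lemmas are the forms we need of \cite[Lemma 3.1]{Liu} and of the product comparison in \cite[\S4]{Liu}.

\begin{lemma}\label{recip}
If $q=q_k\ge2$, then $\sum_{n=1}^{q-1}\|n\alpha\|^{-1}\le Cq\ln q$. If $p/q$ is reduced, $q\ge2$ and $|x|\le\frac1{2q}$, then $\sum_{n=1}^{q-1}\|np/q+x\|^{-1}\le Cq\ln q$.
\end{lemma}
\begin{proof}
In both cases the points are at distance at least $\frac1{2q}$ from $0$ and from each other in $\R/\Z$. Hence each sum is at most $2\sum_{j\le q}2q/j$.
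\end{proof}

\begin{lemma}\label{compare}
Let $x_1,\dots,x_n\in\R\setminus\Z$ and $y_1,\dots,y_n\in\C$ satisfy $|y_j-x_j|\le\delta\le1$. Then
\begin{equation*}
\Big|\prod_{j=1}^n\frac{w(y_j)}{w(x_j)}-1\Big|\le\exp\Big(C\delta\sum_{j=1}^n\frac1{\|x_j\|}\Big)-1.
\end{equation*}
\end{lemma}
\begin{proof}
We have $\sin\pi y_j/\sin\pi x_j=1+u_j$ with $|u_j|\le C\delta/\|x_j\|$. Now use $|\prod(1+u_j)^2-1|\le\exp(2\sum|u_j|)-1$.
\end{proof}

Next we recall the double sine function $S_2$. For $r>0$ put $m=\frac{1+r}2$, and define $F=F_r=S_2(\,\cdot\,|1,r)^{-2}$ by
\begin{equation}\label{Fdef}
\ln F(m+u)=-\int_0^\infty\Big(\frac{\sinh2us}{\sinh s\,\sinh rs}-\frac{2u}{rs}\Big)\frac{ds}s,\qquad|\re u|<m.
\end{equation}
It is known \cite{Ru,KK} that $F$ extends meromorphically to $\C$, that its poles lie in $(-\infty,0]$ and its zeros in $[1+r,\infty)$, and that
\begin{equation}\label{Feq}
F(z+r)=w(z)F(z),\qquad F(z+1)=w(z/r)F(z),\qquad F(z)F(1+r-z)=1.
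\end{equation}
By \eqref{Fdef}, $F>0$ on $(0,1+r)$.

\begin{lemma}\label{Fbound}
Let $r$ range over a compact subset of $(0,\infty)$ and $x$ over a bounded interval. Then, uniformly for $|y|\ge1$,
\begin{equation*}
\ln|F_r(x+iy)|=\frac{2\pi(x-m)}r|y|+O(1),
\end{equation*}
and for each $j\ge1$ the derivative $\partial_r^j\ln F_r(x+iy)$ grows at most polynomially in $|y|$.
\end{lemma}
\begin{proof}
By the second equation in \eqref{Feq}, it is enough to treat $(x,r)$ in a compact subset of $\{0<x<1+r\}$. Put $\xi=x-m$. The function
\begin{equation*}
\frac{\sinh2\xi s}{s\sinh s\,\sinh rs}-\frac{2\xi}{rs^2}
\end{equation*}
is bounded in $L^1(0,\infty)$. Taking real parts in \eqref{Fdef}, we get
\begin{equation*}
\ln|F(x+iy)|=\frac{2\xi}r\int_0^\infty\frac{1-\cos2ys}{s^2}\,ds+O(1)=\frac{2\pi\xi}r|y|+O(1).
\end{equation*}
Each $r$-derivative of the integrand in \eqref{Fdef} is $O(|y|^3)$ for $s\le1$ and $O(|y|s^{-2})$ for $s\ge1$. This gives the second claim.
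\end{proof}

The following lemma is a version of the reciprocity formula of Bettin and Drappeau \cite{BD}.

\begin{lemma}\label{reciprocity}
Let $r=p/q>0$ be reduced. For $x\in\frac1q\Z\cap(0,1+r)$,
\begin{equation*}
b_r(x)\,b_{1/r}(x/r)=pq\,F_r(x).
\end{equation*}
\end{lemma}
\begin{proof}
Let $R(x)=b_r(x)b_{1/r}(x/r)/F(x)>0$. By \eqref{brec} and \eqref{Feq}, $R(x+r)=R(x)$ for $0<x<1$, and $R(x+1)=R(x)$ for $0<x<r$. Write $x=j/q$ with $0<j<p+q$. These relations say that $R$ is unchanged by $j\mapsto j+p \pmod{p+q}$ whenever $j\ne q$. Since $\gcd(p,p+q)=1$, the orbit of $j=p$ visits every nonzero residue and ends at $j=q$. Hence $R$ is constant. Finally, \eqref{refl} and \eqref{Feq} give $R(x)R(1+r-x)=p^2q^2$.
\end{proof}

Fix the irrational number $x_*=1/\sqrt2$ and take $L\ge r$. Let $\Gamma$ be the polygonal path
\begin{equation*}
-L-i\infty\ \to\ -L-i\ \to\ x_*\ \to\ -L+i\ \to\ -L+i\infty.
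\end{equation*}
Define
\begin{equation}\label{ABD}
\begin{gathered}
A(r)=\frac ri\int_\Gamma F_r(z)\sin2\pi z\,dz,\qquad B(r)=\frac ri\int_\Gamma F_r(z)\,dz,\\
D(r)=\frac r{2i}\int_\Gamma F_r(z)\cot\pi z\,dz.
\end{gathered}
\end{equation}
By Lemma \ref{Fbound}, the integrands and their $r$-derivatives decay exponentially, locally uniformly in $r$. So $A,B,D$ are smooth and do not depend on $L$. They are real because $\Gamma$ is symmetric about the real axis.

\begin{lemma}\label{positive}
$B(r)>0$ for all $r>0$.
\end{lemma}
\begin{proof}
We move the contour to a curve on which $F$ is positive. Let $\ell$ be the analytic continuation of $\ln F$ from the strip to the upper half-plane, and let $\theta(x,y)=\im\ell(x+iy)$. Differentiate \eqref{Fdef} twice and expand $1/(\sinh s\sinh rs)$ in exponentials. This gives
\begin{equation}\label{second}
\ell''(z)=2\sum_\lambda\Big(\frac1{(z+\lambda)^2}-\frac1{(1+r-z+\lambda)^2}\Big),
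\end{equation}
where $\lambda=j+kr$ and $(j,k)$ runs over pairs of nonnegative integers. Integrating from $m$ to $z=x+iy$, we find that for $x<m$ and $y>0$,
\begin{equation*}
\partial_x\theta=\im\ell'(z)=2y\sum_\lambda\Big(\frac1{|z+\lambda|^2}-\frac1{|1+r-z+\lambda|^2}\Big)>0.
\end{equation*}
Since $\sinh s>s$, \eqref{Fdef} shows that $\theta(m,y)>0$ for $y>0$ and that $\ell'(m)>0$. By \eqref{Feq}, $\theta(x+r,y)-\theta(x,y)=-2\pi x+O(1)$, so $\theta(x,y)\to-\infty$ as $x\to-\infty$. Hence for each $y>0$ there is a unique $g(y)<m$ with $\theta(g(y),y)=0$, and $g$ is smooth.

By \eqref{second}, $\ell'$ increases on $(0,m]$ from $-\infty$ to $\ell'(m)>0$, so it has a unique zero there. As $y\to0^+$ we have $\theta(x,y)/y\to\ell'(x)$ on this interval, and so $g(y)$ tends to that zero.

For $Y\ge1$ we have $|w(x+iY)|\ge2$. Thus \eqref{Feq} and Lemma \ref{Fbound} give
\begin{equation*}
\int_{-\infty}^m|F(x+iY)|\,dx\le2\int_{m-r}^m|F(x+iY)|\,dx=O(1/Y).
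\end{equation*}
We may therefore replace the upper half $\Gamma_+$ of $\Gamma$ by a segment of $(0,1+r)$ followed by the curve $g(y)+iy$. The segment contributes a real number, and $F>0$ on the curve. Consequently
\begin{equation*}
B(r)=2r\im\int_{\Gamma_+}F(z)\,dz=2r\int_0^\infty F(g(y)+iy)\,dy>0.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{reduce}]
Let $r=p/q$ be reduced. Apply \eqref{trig} and \eqref{tele} with $N=q$ and $K(z)=\cot\pi z$. Since $P_q(r)=0$,
\begin{equation*}
2J(r)\big(\sin2\pi z-t(r)\big)=w(z)\Phi(z+r)-\Phi(z)+\cot\pi z.
\end{equation*}
Multiply by $F(z)$ and integrate over $\Gamma$. By \eqref{Feq}, the two terms containing $\Phi$ contribute $(\int_{\Gamma+r}-\int_\Gamma)F\Phi\,dz$.

Between $\Gamma$ and $\Gamma+r$, the function $F$ is holomorphic and decays exponentially. The poles of $\Phi$ there are the points $x\in\frac1q\Z\cap(x_*,x_*+r)$. If $x\equiv-nr$ modulo $1$ with $0\le n<q$, the residue of $\Phi$ at $x$ is $P_n(r)/\pi=b_r(r-x)/\pi$. By \eqref{refl} and Lemma \ref{reciprocity},
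\begin{equation*}
\Big(\int_{\Gamma+r}-\int_\Gamma\Big)F\Phi\,dz=2i\sum_x\frac{q^2F(x)}{b_r(x)}=\frac{2i}r\sum_xb_{1/r}(x/r)=\frac{2i}rJ(1/r).
\end{equation*}
Multiplying the resulting identity by $r/(2i)$, we get $J(r)(A-Bt)=J(1/r)+D$. This is \eqref{red}. It shows that $h$ is locally bounded below, and $h(1/r)=-h(r)$ gives the bound from above.
\end{proof}

\section{Proof of Theorems \ref{zero} and \ref{rational}}

\begin{proof}[\bf Proof of Theorem \ref{zero}]
Let $r=p/q$ be small and let $I=[\frac r2,1+\frac r2)$. By Lemma \ref{reciprocity} and \eqref{refl} for $1/r$,
\begin{equation*}
J(r)=\sum_{x\in I\cap\frac1q\Z}b_r(x)=\frac1r\sum_{x\in I\cap\frac1q\Z}F(x)\,b_{1/r}\Big(\frac{1-x}r\Big).
\end{equation*}
The last factor depends only on $x$ modulo $r$, and its values on the $p$ classes add up to $J(1/r)$. So $e^{h(r)}$ is a convex combination of numbers of the form
\begin{equation*}
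\Sigma(y)=\frac1r\sum_{x\in I\cap(y+r\Z)}F(x).
\end{equation*}
It suffices to expand $\Sigma(y)$ uniformly in $y$, with coefficients independent of $y$.

By \eqref{Fdef}, $r\ln F(m+u)=G(u,r)$, where
\begin{equation*}
G(u,r)=-\int_0^\infty\Big(\frac{\sinh2us}{\sinh s}\cdot\frac{rs}{\sinh rs}-2u\Big)\frac{ds}{s^2}.
\end{equation*}
This function is smooth on $(-\frac12,\frac12)\times\R$, is even in $r$, and vanishes at $u=0$. By \eqref{Feq}, $G(u+\frac r2,r)-G(u-\frac r2,r)=r\ln w(\frac12+u)$. Since $\int_0^{1/2}\ln w=0$, it follows that
\begin{equation*}
G(u,0)=\int_0^{\frac12+u}\ln w.
\end{equation*}
This has a unique maximum, at $u=\frac13$, with value $v$ and second derivative $-2\sqrt3\,\pi$. For $x\in[\frac1{10},\frac9{10}]$ we get $\ln F(x)=r^{-1}\int_0^x\ln w+O(1)$.

The ends of $I$ are handled by \eqref{Feq}. If $x\in I$ and $x>\frac9{10}$, then $F(x)\le F(x-r)$. If $x\in I$ and $x<\frac1{10}$, choose $n$ with $x+nr\in[\frac1{10},\frac1{10}+r)$. Since $-\ln w$ is positive and decreasing on $(0,\frac1{10}]$,
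\begin{equation*}
\ln F(x)\le\ln F(x+nr)-\ln w(r/2)-\frac1r\int_0^{1/10}\ln w\le C\ln\frac1r.
\end{equation*}

Fix a smooth cutoff $\chi$ supported in $(\frac14,\frac25)$ and equal to $1$ near $\frac13$. Put $\varphi(u)=\chi(u)e^{G(u,r)/r}$. The bounds above give
\begin{equation*}
\Sigma(y)=\frac1r\sum_{n\in\Z}\varphi(y-m+nr)+O(e^{(v-c)/r}).
\end{equation*}
On the support of $\chi$ we have $G\le v-c(u-\frac13)^2+O(r^2)$ and $\partial_uG=O(|u-\frac13|+r^2)$. Hence $\varphi^{(j)}=O_j(r^{-j/2}e^{v/r})$. By Poisson summation, for every $j\ge2$,
\begin{equation*}
\Sigma(y)=\frac1{r^2}\int\varphi(u)\,du+O_j(r^{j/2-2}e^{v/r}).
\end{equation*}
Finally, $\varphi$ is the product of $e^{G(u,0)/r}$ and an amplitude which is smooth in $(u,r)$ and equals $\chi(u)$ at $r=0$. Laplace's method gives an asymptotic expansion
\begin{equation*}
\int\varphi(u)\,du\sim3^{-1/4}r^{1/2}e^{v/r}(1+c_1'r+c_2'r^2+\cdots).
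\end{equation*}
Taking logarithms proves the theorem.
\end{proof}

In the rest of this section $r_0=p/q$ is fixed and $r=r_0+\varepsilon$ is rational. Constants may depend on $r_0$. Let
\begin{equation*}
O_\pm=\{x\in\R/\Z:\ qx\equiv\mp\tfrac16\}.
\end{equation*}
The zeros of $w(qx)-1$ are simple and form the set $O_+\cup O_-$. By \eqref{mult}, there are unique probability measures $\mu_\pm$ on $O_\pm$ whose point masses satisfy
\begin{equation}\label{mupm}
\mu_\pm(x+r_0)=w(x)\mu_\pm(x).
\end{equation}

\begin{lemma}\label{concentrate}
Let $E=\{x:\ qx\in[\frac17,\frac15] \bmod 1\}$. For small $\varepsilon>0$,
\begin{equation*}
\nu_r(E)\le e^{-c/\varepsilon},\qquad \frac1{J(r)}\le e^{-c/\varepsilon}.
\end{equation*}
For small $\varepsilon<0$ the same holds with $-E$ and $|\varepsilon|$ in place of $E$ and $\varepsilon$.
\end{lemma}
\begin{proof}
The two cases are symmetric, so let $\varepsilon>0$. Let $n$ be the integer part of $1/(2q^2\varepsilon)$. Take $x\in E$, with $qx\equiv u\in[\frac17,\frac15]$, and put $y_i=x+iqr$ for $0\le i<n$. Then $qy_i\equiv u+iq^2\varepsilon\in[\frac17,\frac7{10}]$. By \eqref{mult} and Lemma \ref{compare},
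\begin{equation*}
\prod_{j=0}^{q-1}w(y_i+jr)=w(u+iq^2\varepsilon)\,(1+O(\varepsilon)).
\end{equation*}
Therefore
\begin{equation*}
\ln\prod_{j=0}^{nq-1}w(x+jr)=\frac1{q^2\varepsilon}\int_u^{u+1/2}\ln w+O(1)\ge\frac c\varepsilon.
\end{equation*}
Here we used that $\ln w\ge-1$ on $[\frac17,\frac16]$, $\ln w\ge0$ on $[\frac16,\frac56]$ and $\ln w\ge\ln2$ on $[\frac14,\frac12]$. The bound for $\nu_r(E)$ now follows from \eqref{mass}.

The denominator of $r$ is at least $1/(q\varepsilon)$, so $E$ contains an atom of $\nu_r$ when $\varepsilon$ is small. By \eqref{refl}, every atom has mass at least $J(r)^{-2}$. Thus $J(r)^{-2}\le\nu_r(E)$.
\end{proof}

\begin{lemma}\label{expand}
For every $f\in C^\infty(\R/\Z)$, the integral $\int f\,d\nu_r$ has an asymptotic expansion in powers of $\varepsilon$ as $\varepsilon\to0^\pm$. Its constant term is $\int f\,d\mu_\pm$.
\end{lemma}
\begin{proof}
We treat $\varepsilon>0$. Let $f_0=f-\int f\,d\mu_+$ and $S=\sum_{j=0}^{q-1}\LL_{r_0}^j$. By \eqref{mupm}, for $x\in O_+$,
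\begin{equation*}
\mu_+(x)\,Sf_0(x)=\int f_0\,d\mu_+=0.
\end{equation*}
Choose a smooth $1$-periodic function $\chi$ which vanishes near $\frac16$ and equals $1$ outside $[\frac17,\frac15]$ modulo $1$. Then
\begin{equation*}
g(x)=\frac{\chi(qx)}{w(qx)-1}\,Sf_0(x)
\end{equation*}
is smooth. By \eqref{mult}, $(\LL_{r_0}-1)S=\LL_{r_0}^q-1$ is multiplication by $w(qx)-1$. Multiplication by a $1$-periodic function of $qx$ commutes with $\LL_{r_0}$. Hence $\LL_{r_0}g-g=\chi(qx)f_0$.

By Lemma \ref{concentrate}, \eqref{conf} and Taylor's formula, for every $M\geq 0$,
\begin{align*}
\int f_0\,d\nu_r&=\int(\LL_{r_0}g-\LL_rg)\,d\nu_r+O(e^{-c/\varepsilon})\\
&=-\sum_{j=1}^M\frac{\varepsilon^j}{j!}\int w(x)g^{(j)}(x+r_0)\,d\nu_r(x)+O(\varepsilon^{M+1}).
\end{align*}
The case $M=0$ gives the constant term. If every smooth function has an expansion with error $O(\varepsilon^M)$, then this formula gives one for $f$ with error $O(\varepsilon^{M+1})$. The lemma follows by induction.
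\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{rational}]
By \eqref{red} and Lemmas \ref{concentrate} and \ref{expand}, $e^{-h(r)}$ has an asymptotic expansion on each side of $r_0$. The constant terms are positive because $h$ is locally bounded. Hence $h$ also has such expansions, and
\begin{equation*}
e^{-h_0^+}-e^{-h_0^-}=-B(r_0)\Delta,\qquad
\Delta=\sum_{x\in O_+}\sum_{y\in O_-}(\sin2\pi x-\sin2\pi y)\,\mu_+(x)\mu_-(y).
\end{equation*}
Let $K(z)=\cot\pi z$ for $z\notin\Z$, and $K=0$ on $\Z$. By \eqref{trig} and \eqref{mupm}, the pairs with $x+y\not\equiv0$ contribute
\begin{equation*}
\frac12\sum_{x,y}K(x+y)\big(\mu_+(x+r_0)\mu_-(y)-\mu_+(x)\mu_-(y+r_0)\big).
\end{equation*}
This is zero, as one sees by shifting $x$ in the first term and $y$ in the second. Since $2\sin2\pi x=w(x)\cot\pi x$, the remaining pairs give
\begin{equation*}
\Delta=\sum_{x\in O_+}\kappa(x)\cot\pi x,\qquad\kappa(x)=w(x)\mu_+(x)\mu_-(-x).
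\end{equation*}
The forward product at $x$ now cancels the backward product at $-x$. Indeed, by \eqref{mupm} and the evenness of $w$,
\begin{equation*}
\kappa(x+r_0)=\mu_+(x+r_0)\mu_-(-x)=\kappa(x).
\end{equation*}
So $\kappa$ is constant on $O_+$. At $x_0=-\frac1{6q}$ we have $\mu_+(x_0+r_0)=1/Z_+$ and $w(x_0)\mu_-(-x_0)=\mu_-(-x_0+r_0)=1/Z_-$. Hence $\kappa=1/(w(\frac1{6q})Z_+Z_-)$. Finally,
\begin{equation*}
\sum_{x\in O_+}\cot\pi x=q\cot\Big(-\frac\pi6\Big)=-\sqrt3\,q.
\end{equation*}
This proves \eqref{jump}. Since $B(r_0)>0$, we get $h_0^->h_0^+$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section $\alpha>0$ is irrational, $p_k/q_k$ are its convergents, and $k$ is large enough that $q_k\ge2$.

\begin{lemma}\label{growth}
$\ln J(p_k/q_k)=v(a_1+\cdots+a_k)+O(\ln q_k)$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Let $x_i=[0;a_i,\dots,a_k]$ and $x_{k+1}=0$. Then $1/x_i=a_i+x_{i+1}$, so $\ln J(p_k/q_k)=\sum_{i=1}^kh(x_i)$. Apply Theorem \ref{known}(b), and use $x_1\cdots x_k=1/q_k$ and $k=O(\ln q_k)$.
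\end{proof}

The next estimate is the key step. Its right side involves only the first $N$ multiples of $r$, however large the denominator of $r$ may be.

\begin{theorem}\label{key}
Let $N\ge2$, and let $r$ be a rational with denominator at least $N$. Put $\Lambda=\sum_{n=1}^{N-1}\|nr\|^{-1}$. Then
\begin{equation*}
|J_N(r)t(r)-U_N(r)|\le C\Lambda\,(1+P_{N-1}(r)).
\end{equation*}
\end{theorem}
\begin{proof}
We omit the argument $r$ from $P_n,J_N,U_N$. Let $\eta=1/(4\Lambda)$. Define $K(y)=\cot\pi y$ if $\|y\|>\eta$, and $K(y)=0$ otherwise. Then $|K|\le C\Lambda$. Let $E_n=\{y:\|y+nr\|\le\eta\}$. By \eqref{trig} and \eqref{tele},
\begin{equation}\label{split}
2(J_N\sin2\pi y-U_N)=\LL_r\Phi(y)-\Phi(y)+K(y)-P_NK(y+Nr)+\sum_{n=1}^NR_n(y),
\end{equation}
where
\begin{equation*}
R_n(y)=2P_{n-1}(\sin2\pi y-\sin2\pi nr)\,\mathbf 1_{E_n}(y).
\end{equation*}
We integrate \eqref{split} against $\nu_r$. The left side gives $2(J_Nt(r)-U_N)$. Since $|\Phi|\le C\Lambda J_N$ and $J_N\le J(r)$, \eqref{conf} shows that $\LL_r\Phi-\Phi$ contributes $O(\Lambda)$. The two terms with $K$ and the term $R_N$ contribute $O(\Lambda(1+P_{N-1}))$, because $P_N\le4P_{N-1}$.

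Now let $1\le n<N$ and $y\in E_n$. Write $y\equiv-nr+z$ with $|z|\le\eta$. Since $w$ is even,
\begin{equation*}
\prod_{j=0}^{n-1}w(y+jr)=\prod_{i=1}^nw(ir-z).
\end{equation*}
For $1\le i<N$ we have $\eta\le\frac14\|ir\|$, and so $\eta\sum_{i\le n}\|ir-z\|^{-1}\le\frac13$. Lemma \ref{compare}, with $x_i=ir-z$ and $y_i=ir$, gives
\begin{equation*}
P_n\le C\prod_{j=0}^{n-1}w(y+jr).
\end{equation*}
Integrating over $E_n$ and using \eqref{mass}, we obtain
\begin{equation}\label{conj}
P_n\,\nu_r(E_n)\le C.
\end{equation}
On $E_n$ we have $|\sin2\pi y-\sin2\pi nr|\le C\|nr\|$. Also $P_{n-1}=P_n/w(nr)\le P_n\|nr\|^{-2}$. Thus \eqref{conj} yields $\int|R_n|\,d\nu_r\le C/\|nr\|$. The sum of these bounds over $n<N$ is $C\Lambda$.
\end{proof}

\begin{lemma}\label{approx}
There are absolute constants $c_*,C>0$ with the following property. Let $\rho_k=c_*q_k^{-3}$ and $f_k=U_{q_k}/J_{q_k}$. Then $f_k$ is holomorphic and bounded by $C$ in the disc $|z-\alpha|<\rho_k$. For every rational $r$ in this disc,
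\begin{equation*}
|t(r)-f_k(r)|+\frac1{J(r)}\le\frac{q_k^C}{J(p_k/q_k)}.
\end{equation*}
\end{lemma}
\begin{proof}
Write $q=q_k$. Apply Lemma \ref{compare} with $x_j=j\alpha$, $y_j=jz$ and $\delta=c_*q^{-2}$. If $c_*$ is small, Lemma \ref{recip} gives
\begin{equation}\label{disc}
\Big|\frac{P_n(z)}{P_n(\alpha)}-1\Big|\le\frac12\qquad(0\le n<q,\ |z-\alpha|<\rho_k).
\end{equation}
Hence $\re J_q(z)\ge\frac12J_q(\alpha)$ and $|U_q(z)|\le CJ_q(\alpha)$. This proves the first claim.

By \eqref{cf}, $|j\alpha-jp_k/q_k|\le1/q$ for $j<q$. Lemmas \ref{recip} and \ref{compare}, applied in both directions, give
\begin{equation*}
q^{-C}\le\frac{P_n(\alpha)}{P_n(p_k/q_k)}\le q^C\qquad(0\le n<q).
\end{equation*}
(Sharper comparisons of this kind are proved in \cite{AB1}.) Let $r$ be a rational in the disc. By \eqref{cf}, $\|nr\|\ge\frac12\|n\alpha\|$ for $1\le n<q$. So the denominator of $r$ is at least $q$, and $\sum_{n=1}^{q-1}\|nr\|^{-1}\le Cq\ln q$. By \eqref{disc} and \eqref{mult},
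\begin{equation*}
P_{q-1}(r)\le q^C,\qquad J(r)\ge J_q(r)\ge q^{-C}J(p_k/q_k).
\end{equation*}
Theorem \ref{key} with $N=q$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
(a) Here implied constants may depend on $\alpha$ and $M$. Suppose $\sigma(\alpha)>C_0M$. If the absolute constant $C_0$ is large enough, Lemmas \ref{growth} and \ref{approx} show that for all large $k$ and all rationals $r$ with $|r-\alpha|<\rho_k$,
\begin{equation}\label{small}
|t(r)-f_k(r)|+\frac1{J(r)}\le q_{k+1}^{-12(M+1)}.
\end{equation}
The function $g_k=f_{k+1}-f_k$ is bounded by an absolute constant in the disc $|z-\alpha|<\rho_{k+1}$. By \eqref{small} and the density of $\Q$, it is bounded by $2q_{k+1}^{-12(M+1)}$ on the real diameter.

In each half-disc, the diameter has harmonic measure at least $\frac12$ at all points with $|z-\alpha|\le\rho_{k+1}/3$. By the two-constants theorem, $g_k=O(q_{k+1}^{-6(M+1)})$ at these points. Cauchy's estimates then give
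\begin{equation}\label{deriv}
g_k^{(j)}(z)=O\big(q_{k+1}^{-3(M+1)}\big)\qquad(0\le j\le M+1,\ |z-\alpha|\le\rho_{k+1}/4).
\end{equation}
Since $q_{k+2}\ge2q_k$, we can sum \eqref{deriv} over $k$. It follows that the limits $d_j=\lim_kf_k^{(j)}(\alpha)$ exist for $j\le M$, with
\begin{equation*}
f_k^{(j)}(\alpha)=d_j+O\big(q_{k+1}^{-3(M+1)}\big).
\end{equation*}
It also follows that $f_k^{(M+1)}$ is bounded on $|z-\alpha|\le\rho_k/4$, uniformly in $k$.

Given a rational $r$ close to $\alpha$, choose $k$ with $\rho_{k+1}/4<|r-\alpha|\le\rho_k/4$. Then $q_{k+1}^{-3}=O(|r-\alpha|)$. By \eqref{small} and Taylor's formula for $f_k$,
\begin{equation*}
t(r)=\sum_{j=0}^M\frac{d_j}{j!}(r-\alpha)^j+O(|r-\alpha|^{M+1}),\qquad\frac1{J(r)}=O(|r-\alpha|^{M+1}).
\end{equation*}
By \eqref{red}, $e^{-h(r)}$ equals a polynomial up to $O(|r-\alpha|^{M+1})$. This polynomial is positive at $\alpha$ because $h$ is locally bounded. Taking logarithms proves (a).

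(b) Suppose that $h$ is $M$ times differentiable at $\alpha$, with polynomial $T$. Then $|h(r)-T(r)|\le|r-\alpha|^M$ for rationals $r$ near $\alpha$. Let $\delta_k=h_0^--h_0^+$ be the jump of $h$ at $r_0=p_k/q_k$. Taking one-sided limits at $r_0$ and using \eqref{cf}, we get
\begin{equation}\label{upper}
\delta_k\le2q_{k+1}^{-M}
\end{equation}
for large $k$.

On the other hand, Lemmas \ref{recip} and \ref{compare} show that the sums in \eqref{jump} satisfy $Z_\pm\le q_k^CJ(p_k/q_k)$. Near $\alpha$, the function $h$ is bounded and $B$ is bounded below by a positive constant. Hence \eqref{jump}, Lemma \ref{growth} and the inequality $\ln q_k\le a_1+\cdots+a_k$ give
\begin{equation}\label{lower}
\delta_k\ge c(\alpha)\,q_k^{-C}J(p_k/q_k)^{-2}\ge c(\alpha)\,e^{-C_1(a_1+\cdots+a_k)},
\end{equation}
where $C_1$ is absolute. Comparing \eqref{upper} with \eqref{lower} and letting $k\to\infty$, we obtain $\sigma(\alpha)\ge M/C_1$. So (b) holds for any $C_0\ge C_1$.
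\end{proof}

\end{document}
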